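\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bG}{\mathbf G}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\title{A necessary and sufficient condition for\\ edge universality of correlation matrices}
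\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an $M\times N$ data matrix with i.i.d.\ real entries distributed as $\xi$, where $\E\xi=0$, $\E\xi^2=1$ and $N/M\to d_\infty\neq0,1,\infty$. Its correlation matrix is the Gram matrix of the normalized columns. We prove that, at either edge of the spectrum, the extreme eigenvalues obey the Tracy--Widom law with the classical centering and scaling if and only if $t^{\alpha_*}\P(|\xi|>t)\to0$, where $\alpha_*=3$ for $d_\infty<1$ and $\alpha_*=8/3$ for $d_\infty>1$. No symmetry or regular variation is assumed. For $d_\infty>1$, pairs of large entries in a common row displace both edges outward, and we compute the displacement at the critical exponent. The proof is a Green function comparison in which the error made by exchanging a column is evaluated through a second expansion along a row.
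\end{abstract}

\section{Introduction}

This paper determines exactly when the extreme eigenvalues of a sample correlation matrix follow the Tracy--Widom law. Let $X=(x_{ij})$ be an $M\times N$ matrix with independent real entries
\begin{equation}\label{model}
x_{ij}=M^{-1/2}\xi_{ij},\qquad \E\xi_{ij}=0,\qquad \E\xi_{ij}^2=1,
\end{equation}
where the $\xi_{ij}$ in column $j$ are copies of a variable $\xi_j$. Throughout,
\begin{equation}\label{ratio}
d=N/M\to d_\infty\in(0,\infty)\setminus\{1\}.
\end{equation}
Conditions such as $d>1$ refer to this limit. Put $S_j=\sum_ix_{ij}^2$, let $y_j=S_j^{-1/2}(x_{ij})_{i\le M}$ (with $y_j=0$ if $S_j=0$), and let $Y=(y_1,\dots,y_N)$. The \emph{correlation matrix} is $R=Y^TY$. It has the same nonzero eigenvalues as $H=YY^T$.

Among the $\min(M,N)$ nontrivial eigenvalues, let $\lambda_r^+$ be the $r$th largest and $\lambda_r^-$ the $r$th smallest. For $\sigma=\pm$ set
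\[
\lambda_\sigma=(1+\sigma\sqrt d)^2,\qquad \gamma_\sigma=d^{-1/6}\lambda_\sigma^{2/3}M^{-2/3}.
\]
Edge universality at the edge $\sigma$ is the statement that, for every fixed $k$,
\begin{equation}\label{TW}
\bigl(\sigma(\lambda_r^\sigma-\lambda_\sigma)/\gamma_\sigma\bigr)_{r\le k}\Longrightarrow \mathrm{TW}_1 .
\end{equation}
Here $\mathrm{TW}_1$ is the joint limit law of the $k$ largest rescaled GOE eigenvalues.

Correlation matrices are used in place of covariance matrices when the variables have unknown scales, and \eqref{TW} calibrates tests based on their extreme eigenvalues. It was proved for entries with subexponential tails by Pillai and Yin \cite{PY}, and by Bao, Pan and Zhou \cite{BPZ} for entries that are also symmetric. Pillai and Yin expected a moment of some order above four to suffice. For covariance matrices the sharp condition at the upper edge is $t^4\P(|\xi|>t)\to0$, by the work of Ding and Yang \cite{DY}, which follows that of Lee and Yin \cite{LY} on Wigner matrices. At the lower edge Bao, Lee and Xu \cite{BLX} found a transition from Tracy--Widom to Gaussian fluctuations at tail exponent $8/3$, for a class of symmetric laws. Chen and Lyu \cite{CL} recently proved edge universality for columns with dependent coordinates under optimal concentration of quadratic forms. For normalized columns, that hypothesis forces all moments of $\xi$ to be finite.

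For correlation matrices with heavy tails, the available results concern coarser scales. The Marchenko--Pastur law needs only \eqref{model} \cite{Jiang}. The universal central limit theorem for linear statistics holds exactly when $t^3\P(|\xi|>t)\to0$ \cite{LPXZ}. Closest to this paper are the works of Lin, Pan, Zhao and Zhou \cite{LPZZ} and of Li, Lin, Liu, Xie and Zhao \cite{LLLXZ}, which find the first-order limits of the extreme eigenvalues. They show that outliers come from \emph{collisions}, that is, several large entries in one row of $X$. The critical tail exponent for $\lambda_1^+-\lambda_+\to0$ is $2+2/(\lfloor\sqrt{d_\infty}\rfloor+2)$. For $\lambda_1^--\lambda_-\to0$ it is $3$ when $d<1$, while finite variance suffices when $d>1$.

Our main result is the corresponding criterion for the fluctuations. Set
\[
\alpha_*=3\quad\text{if }d<1,\qquad\qquad \alpha_*=8/3\quad\text{if }d>1 .
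\]

\begin{theorem}[Edge universality]\label{main}
Assume \eqref{model} and \eqref{ratio}, and let all $\xi_j$ have the law of a fixed variable $\xi$. For each $\sigma\in\{+,-\}$ the following are equivalent:
\begin{enumerate}
\item[(a)] \eqref{TW} holds for every $k$;
\item[(b)] \eqref{TW} holds for $k=1$;
\item[(c)] $t^{\alpha_*}\P(|\xi|>t)\to0$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

Sufficiency does not require the columns to have the same law, and we can also describe what happens at the exponent $8/3$. For $d>1$ take the $\xi_j$ independent and define
\begin{equation}\label{shift}
a_j=\frac{\xi_j^2}{M+\xi_j^2},\qquad
\Delta_{jk}=\frac{2\sigma\lambda_\sigma}{d^{5/2}}\,\E\frac{(a_ja_k)^2}{1-a_ja_k/d},\qquad
\Delta=\sum_{j<k\le N}\Delta_{jk}.
\end{equation}
For $d<1$ put $\Delta_{jk}=\Delta=0$.

\begin{theorem}\label{second}
Assume \eqref{model} and \eqref{ratio}.
\begin{enumerate}
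\item[(i)] If $t^{\alpha_*}\sup_j\P(|\xi_j|>t)\to0$, then \eqref{TW} holds at both edges.
\item[(ii)] Suppose $\sup_j\E|\xi_j|^{\alpha}<\infty$ for all $\alpha<8/3$. Then \eqref{TW} holds with the centering $\lambda_\sigma+\Delta$ at the lower edge if $d>1$, and at the upper edge if $d>4$.
\end{enumerate}
\end{theorem}

\begin{corollary}
For Student data with $\nu>2$ degrees of freedom, \eqref{TW} holds at either edge if and only if $\nu>\alpha_*$.
\end{corollary}

\begin{remark}
At the lower edge for $d>1$, and at the upper edge for $d\ge4$, condition (c) is strictly stronger than the conditions of \cite{LLLXZ} for the absence of outliers. Unlike \cite{PY}, we state no rate of convergence. We do not treat $d_\infty=1$, nor the fluctuations about the displaced edge for tail exponents below $8/3$.
\end{remark}

Section~\ref{prelim} fixes notation and states a local law. Section~\ref{sketch} explains the ideas. Section~\ref{proof} derives the theorems from the local law and three further lemmas. The two moment lemmas are proved in Section~\ref{moments}, the local law in Section~\ref{local}, and the lemma needed for necessity in Section~\ref{nec}. The letters $c,C$ denote positive constants that may change between occurrences.

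\section{Preliminaries}\label{prelim}

Fix $\sigma$ and write
\[
\lambda=\lambda_\sigma,\qquad \mu=-\frac1{1+\sigma\sqrt d},\qquad \theta=\frac\mu{1+\mu}=-\frac\sigma{\sqrt d}.
\]
Then $1+\mu>0$ unless $d<1$ and $\sigma=-$, and
\begin{equation}\label{alg}
\lambda\mu^2=1,\qquad\lambda(1+\mu)^2=d,\qquad
1+\lambda q-\frac{dq}{1+q}=\frac{\lambda(q-\mu)^2}{1+q}.
\end{equation}
For $z=E+i\eta$ let $G=(H-z)^{-1}$, let $m$ be its normalized trace, and let $q_j=y_j^T(H-y_jy_j^T-z)^{-1}y_j$. We have the standard identities
\begin{equation}\label{ident}
1+zm=\frac1M\sum_jy_j^TGy_j=\frac1M\sum_j\frac{q_j}{1+q_j},\qquad
[z(R-z)^{-1}]_{jj}=-\frac1{1+q_j}.
\end{equation}
With $S=\diag(S_j)$, we also use the matrix indexed by the rows and columns together,
\begin{equation}\label{lin}
\bG=\begin{pmatrix}-z&X\\X^T&-S\end{pmatrix}^{-1}.
\end{equation}
Its diagonal blocks are $G$ and $zS^{-1/2}(R-z)^{-1}S^{-1/2}$. We write $\one$ for a vector of ones and $e=M^{-1/2}\one$.

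\begin{definition}
An event holds \emph{with high probability} if its complement has probability $O(N^{-D})$ for every $D$. We write $U\prec V$ or $U=O_\prec(V)$ if, for every $\eps>0$, $|U|\le N^\eps V$ with high probability, uniformly in all indices. Complements of high probability events are discarded without comment.
\end{definition}

For the rest of this section suppose that, for some $\alpha\in(2,3]$,
\begin{equation}\label{mom}
\sup_j\E|\xi_j|^{\alpha'}<\infty\quad\text{for all }\alpha'<\alpha,\qquad\text{and put }\kappa=N^{1-\alpha/2}.
\end{equation}
Then
\begin{equation}\label{basic}
N\,\E\min(x_{ij}^2,|x_{ij}|^3)\prec\kappa,\qquad
\E\min(|S_j-1|,|S_j-1|^2)\prec\kappa,\qquad \P(S_j<1/2)\le e^{-cN}.
\end{equation}
The second bound is the von Bahr--Esseen inequality with exponent $\alpha'/2$. The third is the lower tail bound for sums of nonnegative variables.

\begin{lemma}[Moments of a normalized column]\label{ymom}
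Let $y=(y(i))_{i\le M}$ be a column of $Y$, and let $a$ be the corresponding variable in \eqref{shift}. Fix $k_1,\dots,k_r\ge1$, of which $b$ differ from $2$. Then
\[
\E\, y(1)^{k_1}\cdots y(r)^{k_r}\prec N^{-r}\kappa^b,
\]
and for $b=0$ this moment is $M^{-r}(1+O_\prec(\kappa))$. For $k\ge2$ we have $M\E y(1)^{2k}=M\E a^k+O_\prec(\kappa^2)$. For a fixed law satisfying only \eqref{model}, $\E y(1)y(2)=O(N^{-2})$.
\end{lemma}

\begin{proof}
We use the Laplace representation of \cite{GGM}. Let $x$ be an entry of the column and $k=\sum k_i$. Up to an exponentially small error the moment equals
\[
\frac1{\Gamma(k/2)}\int_0^M\prod_{i\le r}\E\bigl[(\sqrt s\,x)^{k_i}e^{-sx^2}\bigr]\,(\E e^{-sx^2})^{M-r}\,\frac{ds}s .
\]
The last factor is at most $e^{-cs}$. The $i$th factor is at most $s/M$ if $k_i=2$. Otherwise it is $O(s^{\alpha'/2}\E|x|^{\alpha'})$ for any $\alpha'\in[2,3]$, where for $k_i=1$ we use $\E x=0$. This gives the first and last claims. The case $b=0$ follows by expanding $\|y\|^{2r}=1$. Finally write $y(1)^2=x^2/(x^2+S')$ with $S'$ independent of $x$, expand to first order at $S'=1$, and use \eqref{basic}.
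\end{proof}

\begin{lemma}[Large deviations]\label{LD}
Let $\tau\ge0$. Let $w_i$, $i\le CN$, be independent, with $|w_i|\le CN^{-\tau}$, $\E w_i^2\le C/N$ and $|\E w_i|\le CN^{-1-\tau}$. For deterministic vectors $v_i$ in a Hilbert space and a deterministic matrix $K$,
\begin{align*}
\Bigl\|\sum w_iv_i\Bigr\|&\prec\Bigl(\frac1N\sum\|v_i\|^2\Bigr)^{1/2}+N^{-\tau}\max\|v_i\|,\\
w^TKw-\sum K_{ii}\E w_i^2&\prec\max_i\Bigl(\frac1N\sum_k|K_{ik}|^2\Bigr)^{1/2}+N^{-\tau}\max|K_{ik}|.
\end{align*}
\end{lemma}

After centering, the first bound is Rosenthal's inequality. So is the diagonal part of the second. The off-diagonal part follows by decoupling and two applications of the first bound.

Fix $\tau>0$ so small that $p:=\kappa N^{4\tau}\le N^{-2\tau}$. Call an entry \emph{big} if $|x_{ij}|>N^{-\tau}$; this has probability at most $p/N$. The big entries are the edges of a bipartite graph on the rows and columns. Its components, including isolated vertices, are called \emph{clusters}. Counting connected subgraphs gives
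\begin{equation}\label{count}
\P(\text{the cluster of a given vertex has at least $k$ edges})\le C_kp^k .
\end{equation}
Fix $K_0\ge3$ with $Np^{K_0}\to0$. For a matrix $B$ with columns $b_j$, let $\cC(B)$ have zero diagonal and entries
\[
\cC_{jk}=\frac{b_j^Tb_k}{\sqrt{(1+\|b_j\|^2)(1+\|b_k\|^2)}},\qquad j\ne k .
\]
Note that $\cC\ge-1$, and that $\|\cC\|\le r-1$ if $B$ has $r$ columns.

\begin{definition}[Pruning]
A cluster is \emph{stable} if it has at most $K_0$ edges and $1+\theta\,\cC(B)\ge c_0$ for every matrix $B$ formed by a subset of its big entries. Here $c_0>0$ is a small constant depending on $d_\infty$. To \emph{prune} $X$ is to delete the columns of all unstable clusters. The other columns are \emph{kept}.
\end{definition}

Clusters with one edge are stable, and so are those with two edges if $d>1$. If $d>1$ and $\sigma=-$, every cluster with at most $K_0$ edges is stable, so with probability $1-o(1)$ nothing is pruned. Stability passes to subgraphs. Hence deleting a row or column that lies in a stable cluster commutes with pruning.

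\begin{lemma}[Local law]\label{LL}
Consider the pruned matrix. A bounded number of rows and columns of $X$ may also be deleted, before or after pruning, with the columns normalized afterward. Put $\Psi=\im m+\eta+(N\eta)^{-1}$. There is $c>0$ such that, uniformly for $|E-\lambda|\le N^{-\tau}$ and $N^{-1+\tau}\le\eta\le N^{-\tau}$, the following hold.
\begin{enumerate}
\item[(i)] $m-\mu\prec N^{-c}$, and $G_{ii}-\mu\prec N^{-c}$ for isolated rows $i$. With high probability $\max|G_{ik}|\le C$ and, if $d>1$, $\min_i\re(G_{ii}/\mu)\ge c$.
\item[(ii)] $(1+\mu)/(1+q_j)=[(1+\theta\,\cC)^{-1}]_{jj}+O_\prec(N^{-c})$, where $\cC$ belongs to the cluster of $j$. The main term lies in $[c,C]$.
\item[(iii)] $\im G_{ii}+\im q_j\prec\Psi$. Deleting a row or a column changes $m$ by $O_\prec(\Psi/(N\eta))$.
\item[(iv)] For a further independent normalized column $y$, we have $y^TGy\prec1$ and $y^T(\im G)y\prec\Psi$.
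\item[(v)] $\E\im e^TGe\prec N^{-c}/\eta$.
\end{enumerate}
\end{lemma}

Our reference ensemble has independent uniform signs as its $\xi_{ij}$. For it, \eqref{TW} holds at both edges (\cite{Peche,FS}; see also \cite[Corollary 1.2]{PY}). The strong local law \cite[Lemma 2.3]{PY}, proved in \cite{PYcov}, gives for this ensemble
\begin{equation}\label{ref}
N\eta\im m(E+i\eta)\le(\log N)^{C\log\log N}
\end{equation}
with probability $1-o(1)$, when $|E-\lambda|\le CN^{-2/3}$ and $N^{-3/4}\le\eta\le N^{-2/3}$.

\section{Key ideas and proof sketch}\label{sketch}

This section is heuristic and is not used in the proofs. One large entry does no harm. A column close to the coordinate vector $e_i$ has $y^TGy\approx G_{ii}\approx\mu$, just as a delocalized column does. Two columns that put squared weights $a,a'$ on the same row behave differently: Lemma~\ref{LL}(ii) gives
\[
1+q_j\approx(1+\mu)(1-aa'/d).
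\]
For $d<1$ this can vanish, which produces the outliers of \cite{LPZZ,LLLXZ}. Such pairs are absent exactly when $t^3\P(|\xi|>t)\to0$. For $d>1$ it cannot vanish, but the pairs act collectively. Averaging the last identity of \eqref{alg} and using \eqref{ident} suggests an edge at the point $z$ with
\[
-\mu(z-\lambda)\approx\frac\lambda N\sum_j\frac{(q_j-\mu)^2}{1+q_j}.
\]
This leads to \eqref{shift}. The displacement has order $\kappa^2=N^{2-\alpha}$, which reaches $N^{-2/3}$ at $\alpha=8/3$.

To prove this we exchange the columns one at a time, as Pillai and Yin do. Their argument uses that the moments of normalized and raw columns nearly agree. Here $M\E y(1)^4$ may be as large as $N^{-1/3}$, and the error of one exchange is not $o(1/N)$. It is, however, an explicit average over the diagonal of $G$. We evaluate it by removing a row. Part of it cancels because $\lambda\mu^2=1$, and the remainder has the same effect as a translation of the spectrum. Following a moving edge during a comparison is an idea from the theory of sparse matrices \cite{LS,HLS}.

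We do not need rigidity for the heavy-tailed matrix. A cutoff on $\im m$ is built into the test function, and the comparison itself shows that this cutoff is rarely active. This is why the weak estimates of Lemma~\ref{LL} suffice.

\section{Proof of the main result}\label{proof}

In this section and the next we assume \eqref{mom} with $\alpha=\alpha_*$, except in Lemma~\ref{heavy}. We take $\tau=10^{-3}$ and write $\psi=N^{-1/3}$. Thus $\kappa\le\psi$. By \eqref{count}, a given vertex lies in an unstable cluster with probability $O(N^{-1+12\tau})$.

\begin{theorem}\label{pruned}
Under these assumptions the pruned matrix satisfies \eqref{TW} with the centering $\lambda+\Delta$.
\end{theorem}

\paragraph{The test function.}
Fix real numbers $\omega_1,\dots,\omega_k$ and a deterministic $t\prec\psi^2$. Put
\[
\ell=e^{\sqrt{\log N}},\qquad\eta=N^{-2/3}\ell^{-3},\qquad E_r=\lambda+t+\sigma\gamma_\sigma\omega_r .
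\]
Let $f(u)=\frac12+\frac1\pi(2\arctan u-\arctan\frac u2)$. Then $0\le f\le1$ and $f(u)=1_{u>0}+O(|u|^{-3})$. Define
\[
\cN_r=\tr f\Bigl(\frac{\sigma(H-E_r)}\eta\Bigr),\qquad
\cM_r=\tr\log\frac{(H-E_r)^2+4\eta^2}{(H-E_r)^2+\eta^2}\asymp N\eta\im m(E_r+i\eta).
\]
If $d<1$ and $\sigma=-$, we subtract from $\cN_r$ the number of trivial zero eigenvalues of $H$. On $\{\cM_r\le2\ell\}$, eigenvalues farther than $\ell^2\eta$ from $E_r$ are counted with total error $O(1/\ell)$. So on this event
\begin{equation}\label{sandwich}
\#\{i:\sigma(\lambda_i^\sigma-E_r)>\ell^2\eta\}-o(1)\le\cN_r\le\#\{i:\sigma(\lambda_i^\sigma-E_r)>-\ell^2\eta\}+o(1).
\end{equation}
Let $\Theta=(\cN_r,\cM_r)_{r\le k}$. Let $F$ be a function of $\Theta$ that is bounded together with its derivatives and vanishes unless all $\cM_r\le2\ell$.

Let $z_l$ run through the points $E_r\pm i\eta$, $E_r\pm2i\eta$, with $z_0=E_1+i\eta$. Up to a constant depending on the dimensions, $\Theta=\sum_lc_l\tr\log(H-z_l)$, for fixed vectors $c_l$ with $\sum_l c_l=0$. With principal logarithms, adding a column $y$ changes $\Theta$ by
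\begin{equation}\label{addcol}
\sum_lc_l\log\frac{1+y^TG(z_l)y}{1+\mu}.
\end{equation}
When $1+\mu<0$, the denominator accounts for the loss of a trivial zero. Similarly, for $d>1$, passing to $H$ from its principal submatrix without the index $1$ changes $\Theta$ by
\begin{equation}\label{addrow}
-\sum_lc_l\log\bigl(G_{11}(z_l)/\mu\bigr).
\end{equation}

On the support of $F$ we have $\Psi(z_0)\le C\ell^4\psi$. By Lemma~\ref{LL}(iii), deleting boundedly many rows and columns changes $\Psi$ by a factor $1+o(1)$. Every term below carries $F$ or one of its derivatives as a factor. We may therefore insert the indicator of $\{\Psi\le C\ell^4\psi\}$ for whichever matrix we condition on. \emph{All estimates in this section and the next are understood with this indicator}, so that $\Psi\prec\psi$.

For a function $u(z)$ put $\delta_lu=u(z_l)-\re u(z_0)$. For real $x$ we have $|\delta_l(x-z)^{-1}|\prec\im(x-z_0)^{-1}$. Hence, for real vectors $v,w$,
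\begin{equation}\label{delta}
|v^T(\delta_lG)w|^2\prec (v^T\im G(z_0)v)\,(w^T\im G(z_0)w).
\end{equation}
In particular $\delta_lq_j\prec\psi$. By \eqref{addcol} and Lemma~\ref{LL}(ii), deleting a kept column changes $\Theta$ by $O_\prec(\psi)$.

\paragraph{One exchange.}
Let $X^n$ consist of the first $n$ columns of $X$ and $N-n$ columns of the reference ensemble. Fix $n$. From now on $H,G,m,\Theta$ refer to the matrix obtained from $X^n$ by deleting column $n$ and then pruning. Let $y$ be the normalized $n$th column of either $X^n$ or $X^{n-1}$. Define the traceless symmetric matrices and the quadratic forms
\[
A=\re\frac{G-m}{1+m}(z_0),\qquad A_l=\delta_l\frac{G-m}{1+m},\qquad Z=y^TAy,\qquad Z_l=y^TA_ly .
\]
By Lemma~\ref{LL}, \eqref{delta} and $\tr GG^*=M\im m/\eta$,
\begin{equation}\label{sizes}
A_{ik},\,Z\prec1,\qquad (A_l)_{ik},\,Z_l\prec\psi,\qquad M^{-2}\tr A^2\prec\psi^2 .
\end{equation}
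Put $\Theta'=\Theta+\sum_l c_l\log\frac{1+m(z_l)}{1+\mu}=\Theta+O_\prec(\psi)$. Fix a smooth function $h$, bounded with all its derivatives, such that $h(u)=1/(1+u)$ for $1+u\ge c_1$. Here $c_1>0$ is a sufficiently small constant. With $a$ the variable \eqref{shift} for the law of $y$, let
\[
\beta=M\E a^2\prec\kappa,\qquad J(u)=M\E\bigl[a(1-h(au))\bigr].
\]
Then $\hat J=J/\beta$ has bounded derivatives, $\hat J(0)=0$ and $\hat J'(0)=1$. Finally, let $\av{\cdot}$ denote the average over the row index $i$, and put $[K,K']=2M^{-2}\tr KK'$. The next two lemmas are proved in Section~\ref{moments}.

\begin{lemma}[Averaging over a column]\label{col}
Write $\simeq$ for equality up to a function of $H$ that does not depend on the law of $y$, and an error of $L^1$ norm $O(N^{-1-c})$. Then
\begin{align*}
\E_y\,Z_lh(Z)&\simeq-\beta\bigl(\av{(A_l)_{ii}\hat J(A_{ii})}-[A_l,A]\bigr),\\
\E_y\,Z_lZ_{l'}h(Z)^2&\simeq\beta\bigl(\av{(A_l)_{ii}(A_{l'})_{ii}}-[A_l,A_{l'}]\bigr),\\
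\E_y\,Z_lZ_{l'}Z_{l''}h(Z)^3&\simeq0 .
\end{align*}
\end{lemma}

\begin{lemma}[Averaging over a row]\label{row}
We have $\E\av{A_{ii}^2}\prec\psi$ if $d>1$, and $\E\av{A_{ii}^2}\prec p$ if $d<1$. Now let $d>1$, and let $\phi$ be a partial derivative of $F$ evaluated at $\Theta'$. Then, up to errors $O(\psi^2N^{-c})$,
\begin{align}
\E\,\phi\bigl(\av{(A_l)_{ii}(A_{l'})_{ii}}-[A_l,A_{l'}]\bigr)&=0,\label{row1}\\
\E\,\phi\bigl(\av{(A_l)_{ii}\hat J(A_{ii})}-[A_l,A]\bigr)
&=-\frac{2\theta}{(1+\mu)^2}\sum_{j\ne n}\E\bigl[a_j\hat J(-a_j/d)\bigr]\;\E[\phi\,\delta_lm].\label{row2}
\end{align}
Here $a_j$ refers to the $j$th column of $X^n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{pruned}]
Let $\Phi(n,t)$ be the expectation of $F$ for the pruned version of $X^n$. Put $t_n=\sum_{j<j'\le n}\Delta_{jj'}$, so that $t_n-t_{n-1}\prec\psi^2/N$. We claim that
\begin{equation}\label{step}
\Phi(n,t_n)-\Phi(n-1,t_{n-1})=O(N^{-1-c}).
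\end{equation}

Take $t=t_n$. If column $n$ is kept, then $1+Z\ge c_1$ by Lemma~\ref{LL}(ii). By \eqref{addcol}, the observable of the full pruned matrix is then
\[
\Theta'+\sum_lc_l\log(1+Z_lh(Z)).
\]
If column $n$ is not kept, the full pruned matrix arises from $H$ by deleting columns of its cluster. By \eqref{count} their number is bounded outside an event of probability $N^{-2}$. Both the true observable and the last display are then $\Theta+O_\prec(\psi)$. Using the display in all cases therefore costs $O_\prec(\psi N^{-1+12\tau})$.

By Taylor's formula, the value of $F$ at this point is
\[
F(\Theta')+\sum_{r=1}^3P_r\,h(Z)^r+O_\prec(\psi^4).
\]
Here $P_r$ is homogeneous of degree $r$ in the $Z_l$, its coefficients are combinations of derivatives of $F$ at $\Theta'$, and $P_1=\sum_l(c_l\cdot\nabla F(\Theta'))Z_l$. Apply Lemma~\ref{col} to both choices of $y$ and subtract. The terms that do not depend on the law cancel. For the reference column $\beta\le1/M$, so the remaining terms are $O_\prec(\psi/N)$.

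If $d<1$, the remaining terms for the other column have expectation $O_\prec(\kappa\psi\sqrt p)=O(N^{-1-c})$, and \eqref{step} follows. If $d>1$, we use \eqref{row1} and \eqref{row2}. The definition of $J$ and \eqref{alg} give
\[
\frac{2\theta}{(1+\mu)^2}\E\bigl[a_jJ(-a_j/d)\bigr]=M\Delta_{jn},\qquad j<n,
\]
while the indices $j>n$ contribute $O_\prec(\psi^2/N)$ in total. Thus
\[
\Phi(n,t_n)-\Phi(n-1,t_n)=(t_n-t_{n-1})\,M\,\E\sum_l(c_l\cdot\nabla F(\Theta'))\,m(z_l)+O(N^{-1-c}).
\]
On the other hand, for any of our matrices, $\partial_t\Theta=-M\sum_lc_lm(z_l)\prec N\psi$ and $\partial_t^2\Theta\prec N\psi/\eta$. Deleting column $n$ of $X^{n-1}$ changes $\Theta$ by $O_\prec(\psi)$ and $m$ by $O_\prec(\psi^2)$. So $\Phi(n-1,t_n)-\Phi(n-1,t_{n-1})$ is the negative of the same main term, up to $O_\prec(\psi/N)$. This proves \eqref{step}. Summing over $n$ gives $\Phi(N,\Delta)=\Phi(0,0)+o(1)$.

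Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1/3]$ and to $0$ on $[2/3,\infty)$. First take $F=\prod_r\chi(\cM_r/3\ell)$. By \eqref{ref}, $\Phi(0,0)\to1$, so this product tends to $1$ in probability for both ensembles. Then take $F=\prod_r\chi(\cM_r/3\ell)\chi(\cN_r-r+1)$. The theorem follows from \eqref{sandwich}, since $\ell^2\eta=o(N^{-2/3})$ and the limiting distribution function is continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
By \eqref{count}, with probability $1-o(1)$ every cluster has at most three edges. Each cluster is then a tree with $\|\cC\|\le2$. In the cases listed in (ii) all such clusters are stable, so (ii) follows from Theorem~\ref{pruned}.

For (i), let $r=2$ if $d<1$ and $r=3$ if $d>1$, so that $r\alpha_*/2=r+1$. For fixed $\eps>0$, the expected number of rows with $r$ entries of modulus above $\eps$ is at most $CN^{r+1}\sup_j\P(|\xi_j|>\eps\sqrt M)^r=o(1)$. Suppose there are no such rows. If $d<1$, then $\|\cC\|\le2\eps$ for every cluster. If $d>1$, then $\|\cC\|\le1+2\eps$, because a cluster with three columns is a star centered at a row. The same bounds hold for subsets of the entries. For small $\eps$ nothing is pruned. Finally, for $d>1$ we have $M\E a_j^2\le M\E\min(x_{1j}^4,1)=o(\psi)$ uniformly in $j$, so $\Delta=o(N^{-2/3})$.
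\end{proof}

For necessity we use the following lemma, proved in Section~\ref{nec}.

\begin{lemma}\label{heavy}
In the setting of Theorem~\ref{main}, let $\alpha_0=\sup\{\alpha:\E|\xi|^\alpha<\infty\}$. Suppose that $d<1$ and (c) fails, or that $d>1$ and $\alpha_0<8/3$. Then, for either $\sigma$, the positive part of $\sigma N^{2/3}(\lambda_1^\sigma-\lambda)$ is not tight.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{second}, (c) implies (a), and (a) contains (b). Suppose (c) fails. By Lemma~\ref{heavy} we need only consider $d>1$ and $\alpha_0\ge8/3$, where Theorem~\ref{pruned} applies. Along a subsequence,
\[
M\E a_j^2\ge\tfrac14M\,\P(|\xi|>\sqrt M)\ge c\psi,\qquad\text{so}\qquad\sigma\Delta\ge c\gamma_\sigma .
\]
Pruning can only decrease $\lambda_1^+$, and for $\sigma=-$ nothing is pruned with probability $1-o(1)$. Along this subsequence, therefore,
\[
\P\bigl(\sigma(\lambda_1^\sigma-\lambda)\le\omega\gamma_\sigma\bigr)\le\P(\mathrm{TW}_1\le\omega-c)+o(1)
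\]
for every $\omega$. Hence (b) fails.
\end{proof}

\section{Moment computations}\label{moments}

We write $O_1(u)$ and $O_2(u)$ for random variables whose $L^1$ or $L^2$ norm, respectively, is $O_\prec(u)$.

Let $K_1,\dots,K_r$ be traceless symmetric matrices independent of $y$. Expand $\E_y\prod_sy^TK_sy$ according to the partition of the $2r$ indices into blocks of equal ones. Let $b$ be the number of blocks of size other than $2$. By Lemma~\ref{ymom}, a partition contributes $O_\prec(\kappa^b)$ times the average modulus of the product of matrix entries. Call a block a \emph{loop} if it consists of exactly the two indices of one matrix. Since the traces vanish, a partition with a loop contributes $O_\prec(N^{-1}\prod_s\max_{i,k}|(K_s)_{ik}|)$. In particular, if the entries of $K$ are $O_\prec(1)$, then
\begin{equation}\label{var}
\E_y|y^TKy|^2\prec\kappa\av{|K_{ii}|^2}+M^{-2}\tr KK^*+\psi^2 .
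\end{equation}

\begin{proof}[Proof of Lemma~\ref{row}]
Since the rows are exchangeable, we may replace $\av\cdot$ by the term $i=1$.

\emph{Step 1: expansion of $G_{11}$.}
Delete row $1$ and column $n$ from $X^n$, and prune. Mark the quantities of this matrix by $\circ$, and let $j,k$ run over its columns. Put $\cG=z(R^\circ-z)^{-1}$ and $\hat m=\re m^\circ(z_0)$. The bound \eqref{delta} also holds for $\cG$. By \eqref{ident} and Lemma~\ref{LL},
\[
\delta_l\cG_{jk}\prec\psi,\qquad M^{-2}\sum_{j,k}|\cG_{jk}|^2\prec\psi^2 .
\]
We discard the event that row $1$ lies in an unstable cluster. Then $H$ is obtained by adding the row $(x_{1j})$, and $m-m^\circ\prec\psi^2$. If $d<1$ we also discard the event that this row has a big entry, which has probability $O(p)$, and we replace $x_{1j}$ by $x_{1j}1(|x_{1j}|\le N^{-\tau})$.

Let $\E_1$ denote expectation over this row, and put
\[
w_j=\frac{x_{1j}}{\sqrt{S_j^\circ}},\qquad t_j=\frac1{1-w_j^2\re\cG_{jj}(z_0)},\qquad s_j=1-t_j,\qquad u_j=w_jt_j .
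\]
For $d>1$ we have $\re\cG_{jj}\le-c$, and for $d<1$ the $w_j$ are small. In both cases $0<t_j\le2$, and $s_j$, $u_j$, $w_j^2t_j$ are bounded. By \eqref{basic},
\begin{equation}\label{umom}
|\E_1u_j|+\E_1|u_js_j|+\E_1u_j^4+\Bigl|\E_1u_j^2-\frac1{MS_j^\circ}\Bigr|\prec\frac\psi N,\qquad \E_1s_j^2\prec\frac\kappa N .
\end{equation}
Schur's formula for \eqref{lin} gives
\[
1/G_{11}=-z-\one^T\bigl((1-K)^{-1}-1\bigr)\one,\qquad K=(w_j\cG_{jk}w_k).
\]
Put $L=\cG-\diag(\re\cG_{jj}(z_0))$ and $T=\diag(t_j)$, and define
\[
\hat K_{jk}=\sqrt{t_jt_k}\,w_jL_{jk}w_k,\qquad v_j=\sqrt{t_j}\,w_j(Lu)_j .
\]
Then $1-K=T^{-1/2}(1-\hat K)T^{-1/2}$. Independence and \eqref{umom} give $\E_1(\|\hat K\|_{\rm HS}^2+\|v\|^2)\prec\psi^2$ at each $z_l$. Discarding an event of probability $O_\prec(\psi^2)$, we assume $\|\hat K\|_{\rm HS}\le1/2$ and $\|v\|\le1$. Expanding $(1-\hat K)^{-1}$ to first order, we obtain
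\begin{equation}\label{G11}
\frac1{G_{11}(z_l)}=-z_l+\sum s_j-u^TLu-v^T(1-\hat K)^{-1}v=\frac1{\hat m}+\zeta+\rho-W-Q_l+r_l .
\end{equation}
Here
\[
\zeta=\sum(s_j-\E_1s_j),\qquad W=\sum_{j\ne k}u_ju_k\re\cG_{jk}(z_0),\qquad Q_l=u^T(\delta_l\cG)u,
\]
and $\rho=-\re z_0+\sum\E_1s_j-1/\hat m$ does not depend on the row. We have $\zeta=O_2(\sqrt\kappa)$ and $W=O_2(\psi)$. Lemma~\ref{LD} with $\tau=0$ gives
\[
Q_l\prec u^T\im\cG(z_0)u\prec\psi,\qquad ((\delta_l\cG)u)_j\prec\psi,\qquad\sum w_j^2t_j\prec1 .
\]
Thus $v$ and $\hat K$ vary by $O_\prec(\psi)$ in norm between the points $z_l$. It follows that
\begin{equation}\label{rem}
r_l=O(1),\qquad r_l=O_1(\psi^2),\qquad r_l-r_{l'}=O_2(\psi^2).
\end{equation}

To bound $\rho$, let $\bar q=M^{-1}\sum_j|q_j^\circ-m^\circ|$ at $z_0$, and let $d^\circ$ be the number of columns divided by $M$. By \eqref{basic} and independence of the columns, $M^{-1}\sum_j(1/S_j^\circ-1)=O_2(\psi)$. The two identities \eqref{ident} therefore give
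\[
\sum\E_1s_j=\frac{d^\circ}{1+\hat m}+O(\bar q)+O_2(\psi),\qquad
\frac1{m^\circ}=-z_0+\frac{d^\circ}{1+m^\circ}+O(\bar q+N^{-1}).
\]
Hence $\rho=O(\bar q)+O_2(\psi)$. Applying \eqref{var} to column $j$ and the pruned matrix of the other columns gives $\bar q=O_2(\sqrt\kappa)$. Since $G_{11}$ is bounded, \eqref{G11} gives $G_{11}-m=O_2(\sqrt\kappa)$ off the discarded events. This proves the first assertion of the lemma.

From now on $d>1$. The bound just proved also holds with a further row and column deleted. Inserting it into \eqref{var} improves the estimates to
\begin{equation}\label{rho}
q_j^\circ-m^\circ=O_2(\psi),\qquad\rho=O_2(\psi).
\end{equation}
The integrands in \eqref{row1} and \eqref{row2} are $O_\prec(\psi)$, so events of probability $O_\prec(\psi^2)$ are negligible. They are also negligible for the approximating expressions below.

\emph{Step 2: removing the row from $\phi$.}
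Let $H'$ be the principal submatrix of $H$ without the index $1$. Taking determinants in \eqref{lin} gives
\[
\frac{\det(H'-z)}{\det(H^\circ-z)}=\frac{\det(1-\hat K)}{\prod_jt_j(1+w_j^2)} .
\]
If the row is scaled continuously to zero, $\|\hat K\|_{\rm HS}$ decreases. So this identity holds for the logarithms, with the principal branch of $\tr\log(1-\hat K)$. The denominator is positive and independent of $z$, and
\[
\tr\log(1-\hat K)=-\tr\hat K+O(\|\hat K\|_{\rm HS}^2)=O_2(\psi).
\]
The expression \eqref{addrow} is $O_\prec(\psi)$ by Lemma~\ref{LL}(i) and \eqref{delta}. Therefore $\Theta'-\Theta^\circ=O_2(\psi)$. We may replace $\phi$ by its value $\phi^\circ$ at $\Theta^\circ$ at a cost $O_\prec(\psi^{5/2})$, and it remains to compute $\E_1$.

\emph{Step 3: the cancellation.}
Put $\Gamma(s)=\hat m\,h(\hat ms)$ and $\cD(s)=(\Gamma(s)-\hat m)/(1+\hat m)$. We have $\re(\hat m/G_{11})\ge c$. So by \eqref{G11}, outside an event of probability $O_\prec(\psi^2)$, we have $1+\hat m\zeta\ge c_1$ and $\Gamma(\zeta)=(1/\hat m+\zeta)^{-1}$. Inverting \eqref{G11} and using \eqref{rem} and \eqref{rho}, we get
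\begin{align}
A_{11}-\cD(\zeta)&=\frac{\mu^2}{1+\mu}(W-\rho)+O_1(\psi N^{-c}),\qquad A_{11}-\cD(\zeta)=O_2(\psi),\label{A11}\\
(1+\hat m)(A_l)_{11}&=\Gamma(\zeta)^2Q_l-(1+\cD(\zeta))\,\delta_lm^\circ+O_2(\psi^2).\label{Al}
\end{align}
Split $Q_l=W_l+\sum u_j^2\delta_l\cG_{jj}$ into its off-diagonal and diagonal parts. Both are $O_\prec(\psi)$. Now $1/S_j^\circ-1=O_2(\sqrt\psi)$, and $\tr\cG-z\tr G^\circ$ does not depend on $z$. So \eqref{umom} gives
\begin{equation}\label{diagQ}
\sum u_j^2\,\delta_l\cG_{jj}=\lambda\,\delta_lm^\circ+O_2(\psi^{3/2}).
\end{equation}
Because $\lambda\mu^2=1$, the terms with $\delta_lm^\circ$ in \eqref{Al} cancel to leading order:
\begin{equation}\label{Al2}
(A_l)_{11}=\frac{\mu^2}{1+\mu}W_l+O_2(\psi N^{-c}).
\end{equation}
By \eqref{umom} we have $\E_1W_l\prec\psi^3$ and, up to $O_1(\psi^{5/2})$,
\[
\E_1W_lW_{l'}=[\delta_l\cG,\delta_{l'}\cG],\qquad\E_1W_lW=[\delta_l\cG,\re\cG(z_0)].
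\]
Let $z,z'$ be among the $z_l$. Then $M^{-1}\tr G(z)G(z')$ is a difference quotient or a derivative of $m$. Hence $m-m^\circ\prec\psi^2$ and Cauchy's estimate give $[G(z),G(z')]=[G^\circ(z),G^\circ(z')]+O_\prec(\psi^3)$. Also $\tr\cG(z)\cG(z')=zz'\tr G^\circ(z)G^\circ(z')+O(N)$. Using $\lambda^2\mu^4=1$, we conclude that
\[
\Bigl[\frac{G-m}{1+m}(z),\frac{G-m}{1+m}(z')\Bigr]=\frac{\mu^4}{(1+\mu)^2}[\cG(z),\cG(z')]+O_\prec(\psi^2N^{-c}).
\]
Together with \eqref{Al2} this proves \eqref{row1}.

Put $g=\hat J\circ\cD$. Then $\hat J(A_{11})-g(\zeta)=A_{11}-\cD(\zeta)+O_1(\psi^{3/2})$. So \eqref{A11} and the same computation give
\[
\E\,\phi^\circ\bigl((A_l)_{11}\hat J(A_{11})-[A_l,A]\bigr)=\E\,\phi^\circ(A_l)_{11}\,g(\zeta)+O(\psi^2N^{-c}).
\]

\emph{Step 4: the displacement.}
Let $g_1=\Gamma^2g$ and $g_2=(1+\cD)g$. These functions vanish at $0$ and are bounded with their derivatives. We claim that, for $j\neq k$ and $i=1,2$,
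\begin{align*}
\E_1u_ju_kg_1(\zeta)&\prec\psi^2/N^2,\\
\E_1u_j^2g_1(\zeta)&=\E_1u_j^2\;\E_1g_1(\zeta)+\E_1u_j^2g_1(s_j)+O_\prec(\psi^{3/2}/N),\\
\E_1g_i(\zeta)&=\sum_j\E_1\bigl[g_i(s_j)-g_i'(0)s_j\bigr]+O_\prec(\psi^{3/2})\prec\psi .
\end{align*}
For the first, the functional $\varphi\mapsto\E_1u_j\varphi(s_j)$ has norm $O_\prec(\psi/N)$ on $C^1$ by \eqref{umom}; apply this in $j$ and in $k$. For the second, use $g_1(\zeta'+s)=g_1(\zeta')+g_1(s)+O(|\zeta's|)$, where $\zeta'$ omits the $j$th summand of $\zeta$. For the third, add the centered summands one at a time and use
\[
g_i(\zeta'+s)-g_i(\zeta')-g_i'(\zeta')s=g_i(s)-g_i'(0)s+O(|\zeta'|s^2).
\]
In the last two cases $\E_1|\zeta'|\prec\sqrt\psi$, and the centering $\E_1s_j=O(1/N)$ is negligible.

Let $g_3=\lambda g_1-g_2$. From these three estimates, \eqref{Al} and \eqref{diagQ},
\[
(1+\hat m)\,\E_1(A_l)_{11}g(\zeta)=\delta_lm^\circ\sum_j\E_1\bigl[g_3(s_j)-g_3'(0)s_j\bigr]+\sum_j\delta_l\cG_{jj}\,\E_1u_j^2g_1(s_j)+O_1(\psi^{5/2}).
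\]
The integrands on the right are $O(\min(x_{1j}^4,1))$. So are their derivatives in the parameters $\hat m$, $\re\cG_{jj}(z_0)$ and $S_j^\circ$. We may therefore replace these parameters by $\mu$, $-1/(1+\mu)$ and $1$, at a cost $O_1(\psi^2N^{-c})$. After this replacement $g_3'(0)=0$ and, with $a_j=x_{1j}^2/(1+x_{1j}^2)$,
\[
\Gamma(s_j)=\mu(1-\theta a_j),\qquad\cD(s_j)=-\theta^2a_j=-a_j/d,\qquad u_j^2\Gamma(s_j)^2=\mu^2a_j(1-a_j).
\]

Next, $\delta_l\cG_{jj}=(1+\mu)^{-2}\delta_lq_j^\circ+O_1(\psi N^{-c})$. Deleting column $j$ changes $\phi^\circ$ by $O_\prec(\psi)$ and $m^\circ$ by $O_\prec(\psi^2)$. By Lemma~\ref{ymom}, the average of $\delta_lq_j^\circ$ over column $j$ is the value of $\delta_lm^\circ$ after this deletion, up to $O_\prec(\psi^3)$. The event that $j$ is pruned is negligible. Thus
\[
\E\,\phi^\circ\delta_l\cG_{jj}=(1+\mu)^{-2}\,\E\,\phi^\circ\delta_lm^\circ+O(\psi N^{-c}).
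\]
Finally $\E\phi^\circ\delta_lm^\circ=\E\phi\,\delta_lm+O_\prec(\psi^2)$, and
\[
(1-\theta a)^2-(1-\theta^2a)+\theta^2a(1-a)=-2\theta(1-\theta)a=-\frac{2\theta a}{1+\mu}.
\]
This gives \eqref{row2}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{col}]
All entries of $A_l$ are $O_\prec(\psi)$. In quadratic mean over the indices and the randomness, the off-diagonal entries of $A$ are $O_\prec(\psi)$ by \eqref{sizes}, and the diagonal ones are $O_\prec(\sqrt\psi)$ by Lemma~\ref{row}. So $Z=O_2(\psi)$ by \eqref{var}. We may thus replace $h(Z)^2$ by $1-2Z$ in the second claim, and $h(Z)^3$ by $1$ in the third. In the first claim we write $h(u)=1-u+u^2-h_3(u)$, where $h_3(u)=O(|u|^3)$. Every product to be computed contains some $Z_l$, so partitions with a loop contribute $O_\prec(\psi/N)$. We ignore them.

\emph{One factor.} By Lemma~\ref{ymom}, \eqref{delta} and Lemma~\ref{LL}(v),
\[
\E_yZ_l=M\,\E[y(1)y(2)]\;e^TA_le=O_1(N^{-1-c}).
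\]

\emph{Two factors.} Let $K$ be $A$ or $A_{l'}$. Partitions with $b\ge2$ contribute $O_1(\psi^{7/2})$. What remains are two pairings and the partition with one block. Since $M^2\E y(1)^2y(2)^2=1-M\E y(1)^4+O(1/N)$, we get
\[
\E_yZ_l\,y^TKy=[A_l,K]+\beta\bigl(\av{(A_l)_{ii}K_{ii}}-[A_l,K]\bigr)+O_1(\psi^{7/2}).
\]

\emph{Three factors.} Pairings involve only off-diagonal entries and contribute $O_\prec(\psi^3)$. Their weight is $M^{-3}(1+O_\prec(\psi))$, so they are $\simeq0$. A partition with $b\ge1$ contributes $O_1(\psi^{7/2})$, unless $b=1$ and two of the factors are diagonal entries of $A$. In the absence of loops, this forces a single block. Therefore
\[
\E_yZ_lZ_{l'}Z_{l''}\simeq0,\qquad\E_yZ_lZ_{l'}Z\simeq0,\qquad\E_yZ_lZ^2\simeq M\E a^3\,\av{(A_l)_{ii}A_{ii}^2}.
\]

\emph{The remainder.} By the definition of $J$, it remains to show that
\begin{equation}\label{h3}
\E_yZ_lh_3(Z)=\sum_i(A_l)_{ii}\,\E_a[a\,h_3(aA_{ii})]+O_1(N^{-1-c}).
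\end{equation}
Let $I$ be the set of nonisolated rows of the matrix defining $H$, so that $\E|I|\le CNp$. The event that $y$ is pruned is negligible. If $y$ is kept and has no big entry in $I$, then $Z\prec N^{-c}$ by Lemma~\ref{LL}(ii), and the contribution is $O_\prec(\psi N^{-c}\E Z^2)$. The event that $y$ has a big entry in $I$ and a second big entry has probability $O(p^3)$, and contributes $O_\prec(\psi p^3)$. So, with $x_i$ the raw entries of $y$, the left side of \eqref{h3} may be replaced by
\[
\sum_{i\in I}\E_y\bigl[Z_lh_3(Z);\ x_i\text{ is big}\bigr].
\]

Fix $i$ and condition on $x_i$. Write $y=\pm\sqrt{a'}\,e_i+\sqrt{1-a'}\,w$, where $w$ is the normalized vector of the other entries. It is independent of $x_i$. By \eqref{basic}, replacing $a'$ by $a=x_i^2/(1+x_i^2)$ changes both coefficients by $O_1(\sqrt\psi)$.

The quantities $(Aw)_i$ and $w^TAw$ are $O_\prec(1)$. They are also $O_2(\sqrt\psi)$, by Lemma~\ref{ymom}, \eqref{var} and $\sum_k|G_{ik}|^2=\im G_{ii}/\eta$. The quantities $(A_lw)_i$ and $w^TA_lw$ are $O_\prec(\psi)$, and their means are $O_\prec(\psi^2)$ by Lemma~\ref{ymom}. The conditional expectation of $Z_lh_3(Z)$ is therefore $a(A_l)_{ii}h_3(aA_{ii})+O_\prec(\psi^{3/2})$. The errors add up to $O_1(p^2\psi^{3/2})$.

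Finally, we drop the restrictions that $i\in I$ and that $x_i$ is big. In the added terms $aA_{ii}\prec N^{-c}$, so they total $O_\prec(\psi\beta N^{-c}\av{A_{ii}^2})=O_1(N^{-1-c})$. This proves \eqref{h3}.
\end{proof}

\section{Proof of the local law}\label{local}

As in \cite{LY,Agg}, we condition on the positions and values of the big entries. With high probability there are at most $N^{1-\tau}$ of them. The matrices in Lemma~\ref{LL} then belong to the following class. The dimensions are $M+O(1)$ and $N+O(N^{1-\tau})$. There are at most $N^{1-\tau}$ big entries, which are deterministic and form stable clusters. The other entries are independent, satisfy the hypotheses of Lemma~\ref{LD}, and have second moment $(1+O(N^{-\tau}))/M$.

This class is closed under boundedly many deletions, and all estimates below are uniform over it. Let $b_j$ be the big part of column $j$. Then $S_j=1+\|b_j\|^2+O_\prec(N^{-\tau})$.

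Let $P$ be the projection onto the row indices. From \eqref{lin} and $S\ge1/2$, for any index $a$,
\begin{equation}\label{ward}
\eta\|P\bG e_a\|^2=\im\bG_{aa},\qquad\|\bG e_a\|^2\le C\|P\bG e_a\|^2+C|\bG_{aa}| .
\end{equation}
For the inequality, pair the two block rows of $\bG^{-1}(\bG e_a)=e_a$ with the corresponding parts of $\bG e_a$, and eliminate the term containing $X$.

Let $\Xi=\max_{a,b}|\bG_{ab}|$. At $\eta=1$ we have $\Xi\le C$. Since $\partial_z\bG=\bG P\bG$, \eqref{ward} shows that $\eta\,\Xi$ is nondecreasing in $\eta$. We use the induction on scales of \cite{BKY}. To obtain $\Xi\prec1$ for $N^{-1+\tau}\le\eta\le1$, it suffices to deduce it at a given $z$ from the bound $\Xi\prec N^{\tau/100}$ for the whole class.

\emph{Step 1: removing a cluster.}
Let $V$ be a cluster, and let $\bG^\circ$ belong to the matrix with the rows and columns of $V$ deleted. For $a\in V$ let $w_a$ be the vector of entries joining $a$ to $V^c$. These entries are not big, and they are independent of $\bG^\circ$. Let $U\geq0$ be diagonal, with $U_{jj}^2=\sum_{\text{rows }i\in V}x_{ij}^2$ on the column indices and zero on the row indices. The $V^c$ block of $\bG^{-1}$ is $(\bG^\circ)^{-1}-U^2$. Put
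\[
K=U\bG^\circ U,\qquad\tilde w_a=w_a+U(1-K)^{-1}U\bG^\circ w_a,\qquad\tilde W=(\tilde w_a)_{a\in V}.
\]
Schur's formula gives
\begin{equation}\label{schur}
\begin{gathered}
(\bG_{VV})^{-1}=(\bG^{-1})_{VV}-(w_a^T\bG^\circ\tilde w_b)_{a,b},\qquad\bG_{V^cV}=-\bG^\circ\tilde W\bG_{VV},\\
\bG_{V^cV^c}=\bG^\circ+\bG^\circ U(1-K)^{-1}U\bG^\circ+\bG^\circ\tilde W\bG_{VV}\tilde W^T\bG^\circ .
\end{gathered}
\end{equation}
We have $\tr U^2\prec1$. By Lemma~\ref{LD}, \eqref{ward} and $N\eta\ge N^\tau$,
\[
\|\bG^\circ w_a\|_\infty+\max_b\|U\bG^\circ e_b\|\prec N^{-\tau/3}.
\]
Consequently $\|K\|_{\rm HS}$, $\|U\bG^\circ w_a\|$ and $\|\tilde w_a-w_a\|_1$ are $O_\prec(N^{-\tau/3})$. By \eqref{schur}, the diagonal entries of $\bG$ and $\bG^\circ$ on $V^c$ differ by $O_\prec(N^{-\tau/2})$.

Let $m_c=M^{-1}\sum_{\text{columns}}\bG_{jj}$, and let $B$ be the matrix of big entries of $V$. The quadratic bound of Lemma~\ref{LD} now gives
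\begin{equation}\label{block}
(\bG_{VV})^{-1}=\begin{pmatrix}-z-m_c&B\\B^T&-1-m-\diag\|b_j\|^2\end{pmatrix}+O_\prec(N^{-\tau/3}).
\end{equation}

\emph{Step 2: proof of (i) and (ii).}
For each isolated vertex $a$, multiply \eqref{block} by $\bG_{aa}$, and average over the rows and over the columns. The nonisolated vertices form a fraction $O(N^{-\tau})$. Hence $m(z+m_c)=-1$ and $m_c(1+m)=-d$, up to $O_\prec(N^{-\tau/4})$, and so
\[
zm^2+(z+1-d)m+1\prec N^{-\tau/5}.
\]
The roots of this polynomial are the Marchenko--Pastur transform $m_1$ for $H$, which has $m_1(\lambda)=\mu$, and $m_2=1/(zm_1)$. The explicit formula for the roots gives
\[
|m_1-m_2|\le C\sqrt\eta+CN^{-\tau/2},\qquad\im m_2\le-c\sqrt\eta+CN^{-\tau/2}.
\]
Now $m$ is within $O_\prec(N^{-\tau/10})$ of a root, and $\im m>0$. In either case it follows that $m-m_1\prec N^{-\tau/10}$.

In \eqref{block} we may thus replace $m$ by $m_1$ and $-z-m_c$ by $1/m_1$. Scale the column index $j$ by $(1+\|b_j\|^2)^{-1/2}$ on both sides, which does not increase the error. The resulting matrix is bounded, and its Schur complement on the columns is
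\[
-(1+m_1)\bigl(1+\theta_1\,\cC(B)\bigr),\qquad\theta_1=\frac{m_1}{1+m_1}.
\]
This has a bounded inverse. For $\eta$ below a small constant this follows from stability, and for larger $\eta$ from $\im\theta_1\ge c$. Hence $\bG_{VV}=O(1)$, and $\bG_{V^cV}\prec N^{-\tau/4}$ entrywise by \eqref{schur}. This completes the induction.

For $\eta\le N^{-\tau}$ we may replace $m_1$ by $\mu$. Since $S_j\bG_{jj}=-1/(1+q_j)$, this gives (ii), and also (i) except for its last claim. For that claim let $d>1$. If $\sigma=+$, then $\mu<0$ and the scaled matrix is bounded and negative definite. If $\sigma=-$, then $\mu>0$ and its Schur complement on the rows is bounded and positive definite. In both cases $\re(G_{ii}/\mu)\ge c$.

\emph{Step 3: proof of (iii) and (iv).}
Let $\Lambda=\max_a\im\bG_{aa}$. We have $\im m_c\le C\im(zm)\le C(\im m+\eta)$. Apply Lemma~\ref{LD} to the vectors $P\bG^\circ e_b$, and use \eqref{ward} and the bound on $\|\tilde w_a-w_a\|_1$. This gives
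\[
\eta\|P\bG^\circ\tilde w_a\|^2\prec\im m^\circ+\eta+N^{-\tau/2}\Lambda^\circ .
\]
By \eqref{schur} and \eqref{ward}, the same bound holds for $\im\bG_{aa}$, $a\in V$. Taking the trace against $P$ in \eqref{schur} gives
\[
m-m^\circ\prec\frac{\Lambda^\circ+\eta}{N\eta}\prec\frac1{N\eta}.
\]
Therefore $\Lambda\prec\Psi+N^{-\tau/2}\max_V\Lambda^\circ$. Iterating this $O(1/\tau)$ times yields $\Lambda\prec\Psi$, and then $m-m^\circ\prec\Psi/(N\eta)$. To treat the deletion of a single vertex, compare both matrices with the one in which its whole cluster is deleted.

For (iv), condition on the big entries of $y$, whose number is $O_\prec(1)$. Apply Lemma~\ref{LD} to the other entries, using $\Xi\prec1$ and $\Lambda\prec\Psi$. The same argument for column $j$ gives $\im q_j\prec\Psi$.

\emph{Step 4: proof of (v).}
Regard $\one$ as supported on the row indices. For an isolated row $i$, \eqref{schur} gives $(G\one)_i=G_{ii}(1-\tilde w_i^T\bG^\circ\one)$. Since $\|\bG^\circ\one\|\le C\sqrt N/\eta$, both $w_i^T\bG^\circ\one$ and $\|U\bG^\circ\one\|$ have $L^2$ norm $O(1/\eta)$, and the former has mean $O(N^{-\tau}/\eta)$. Moreover
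\[
(\tilde w_i-w_i)^T\bG^\circ\one\prec N^{-\tau/3}\|U\bG^\circ\one\|,\qquad G_{ii}-\mu\prec N^{-c}.
\]
Hence $\E(G\one)_i\prec N^{-c}/\eta$. By the Cauchy--Schwarz inequality, the nonisolated rows contribute $O(N^{-\tau/2}/\eta)$ to $e^TGe=M^{-1}\sum_i(G\one)_i$. This proves (v). \qed

\section{Necessity for heavier tails}\label{nec}

We prove Lemma~\ref{heavy} by contradiction. Assume throughout that the positive part of $\sigma N^{2/3}(\lambda_1^\sigma-\lambda)$ is tight.

\paragraph{Case 1: $d>1$ and $2<\alpha_0<8/3$.}
We use Section~\ref{prelim} with $\alpha=\alpha_0$. Put $\delta=\kappa^2N^{-3\tau}$ and $\eps=N^{-1+\tau}/\delta$. For small $\tau$ we have $N^{-2/3+\tau}\le\delta\le N^{-2\tau}$ and $\eps^2+p^3\le\delta$. Let $H$ be the pruned matrix, and put
\[
\chi=g\bigl(\sigma(\lambda_1^\sigma(H)-\lambda)/\delta\bigr)^2,
\]
where $g$ is $1$ on $(-\infty,1]$, $0$ on $[2,\infty)$ and linear in between. Pruning decreases $\lambda_1^+$, and for $\sigma=-$ it occurs with probability $o(1)$. So our assumption gives $\P(\chi=1)\to1$.

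Let $H',G',m',\chi'$ belong to the pruned matrix of the columns $2,\dots,N$. Let $I$ be the indicator that column $1$ is kept, and let $q=y_1^TG'y_1$. When $I=1$ we have $H=H'+y_1y_1^T$. Then $\arg(1+q(z))$ is the sum of the angles that the intervals $[\lambda_i(H'),\lambda_i(H)]$ subtend at $z$. By Lemma~\ref{LL}(ii) this sum is $o(1)$ at $\eta=N^{-1+\tau}$. So each interval meets $\{|E-\lambda|\le N^{-\tau}\}$ in length at most $N^{-1+\tau}$. Hence
\begin{equation}\label{chi}
|\sqrt\chi-\sqrt{\chi'}|\le\eps\qquad\text{when }I=1 .
\end{equation}

Consider the real points $z_s=\lambda+s\sigma\delta$, $s=4,5$. If $I=1$ and $\chi+\chi'>0$, both spectra lie on the inner side of $z_s$, at distance at least $\delta$. For $|x-z_s|\ge\delta$,
\[
|(x-z_s)^{-1}-(x-z_s-i\delta)^{-1}|\le C\im(x-z_s-i\delta)^{-1}.
\]
So the estimates of Lemma~\ref{LL} for $m$, $q_j$ and $q$ transfer from $z_s+i\delta$ to $z_s$, on the support of the relevant cutoff. In particular $1+q_j\asymp1$ for kept columns, and $\chi'q\prec1$.

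Average the last identity of \eqref{alg} over the kept columns, and use \eqref{ident} and exchangeability. A column is pruned with probability $O(p^3)$, so at $z=z_s$ we get
\begin{equation}\label{convex}
c\,\E\chi I(q-\mu)^2\le\E\chi I(q-m')+\E\chi I(m'-m)+C\delta .
\end{equation}
Let $U^2=\sum_s\E\chi'(q(z_s)-\mu)^2$. If $\chi'>0$, Lemma~\ref{ymom} gives $\E_{y_1}q=m'+O_\prec(\kappa^2/(N\delta))=m'+O_\prec(\delta)$. Therefore
\[
\E\chi'I(q-m')\prec\delta,\qquad\E\chi'(q-m')^2\le U^2+O_\prec(\delta).
\]
By \eqref{chi}, $|\chi-\chi'|\le2\eps\sqrt{\chi'}+\eps^2$ when $I=1$. So the first term on the right of \eqref{convex} is at most $C\eps U+O_\prec(\delta)$. The second obeys the same bound, because
\[
m'-m=\frac{y_1^TG'(z_s)^2y_1}{M(1+q)}\le\frac{C\,|q(z_4)-q(z_5)|}{N\delta}.
\]
Also $\chi\ge\chi'/2-\eps^2$ when $I=1$. Summing \eqref{convex} over $s$ thus gives $U^2\le C\eps U+O_\prec(\delta)$. It follows that $U^2\prec\delta$, and then
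\begin{equation}\label{upper}
\E\chi I(q-\mu)^2\prec\delta .
\end{equation}

By the definition of $\alpha_0$, along a subsequence $p_*:=M\P(|x_{11}|>1)\ge\kappa N^{-\tau}$. With probability $1-o(1)$, at least $cNp_*^2$ rows contain two entries of modulus above $1$. By \eqref{count}, only $o(Np_*^2)$ of these rows lie in clusters with a third edge. Each remaining row gives two kept columns with $|\cC_{jk}|\ge1/2$. For these columns Lemma~\ref{LL}(ii) gives
\[
q_j-\mu=-(1+\mu)\theta^2\cC_{jk}^2+o(1).
\]
By exchangeability, the left side of \eqref{upper} is at least $cp_*^2\ge c\delta N^\tau$. This is a contradiction.

\medskip
For the other cases fix a large constant $L$. Call column $j$ \emph{peaked at $i$} if $|x_{ij}|\ge L$ and $\sum_{k\ne i}x_{kj}^2\le2$. This has probability $\varpi=(1-o(1))\P(|\xi|\ge L\sqrt M)$, and $N\varpi\to0$. The columns are peaked independently, each at a uniformly distributed row. By the second moment method, if $N^{k+1}\varpi^k\ge c$, then with probability bounded below some row carries $k$ peaks.

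If $y,y'$ are peaked at the same row, then $\|y-sy'\|^2\le C/L^2$ for a suitable sign $s$. Conditionally on being peaked, a column has $\E(e^Ty)^2=O(1/N)$. Finally, if a random vector $v$ has exchangeable coordinates, then $\E vv^T$ is a combination of the identity and $ee^T$.

\paragraph{Case 2: $d<1$ and (c) fails.}
This is the collision mechanism of \cite{LPZZ,LLLXZ}. We give a short argument that requires no regularity of the tail. Along a subsequence $N^3\varpi^2\ge c(L)$. So with probability bounded below, two columns $y,y'$ are peaked at the same row. Then $\lambda_1^-\le1-|y^Ty'|\le C/L^2$, which settles $\sigma=-$.

For $\sigma=+$, condition on the set of peaked columns, which has size $o(N)$ with probability $1-o(1)$, and on the labels of the first such pair. Let $H'$ be the contribution to $H$ of the unpeaked columns. Let $v$ be the unit vector along $y+sy'$. It is exchangeable and independent of $H'$, and
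\[
H\ge H'+(2-C/L^2)\,vv^T .
\]
Put $z=\lambda+\eps$ and $f(x)=1/\max(z-x,\eps)$, for a small constant $\eps$. If $\lambda_1^+<z$, then $(2-C/L^2)\,v^Tf(H')v\le1$. On the other hand, $H'$ satisfies the Marchenko--Pastur law, by \cite{Jiang} and the rank inequality. So $\E v^Tf(H')v=-m_1(z)+o(1)$, and $-m_1(z)\to1/(1+\sqrt d)>1/2$ as $\eps\to0$. Take $\eps$ small and $L$ large. Since $f$ is bounded, $\lambda_1^+\ge\lambda+\eps$ with probability bounded below. This is a contradiction.

\paragraph{Case 3: $d>1$ and $\alpha_0=2$.}
For every $\eps>0$ we have $N\varpi\ge N^{-\eps}$ along a subsequence. So for each fixed $k$, with probability bounded below along a subsequence, some row $i$ carries $k$ peaks. Then $\lambda_1^+\ge H_{ii}\ge k/2$, which settles $\sigma=+$.

Let $\sigma=-$, so that $\mu>0$. Take a subsequence with $N\varpi\ge N^{-1/100}$, and put $\delta=N^{-1/20}$ and $z=\lambda-2\delta$. Append further independent columns, and set $H_n=\sum_{j\le n}y_jy_j^T$ and $\Omega_n=\{H_n\ge\lambda-\delta\}$. These events increase with $n$, and $\P(\Omega_N)\to1$. Choose $n\in[N+2,N+\sqrt N]$ with $\P(\Omega_n\setminus\Omega_{n-2})\le CN^{-1/2}$. On $\Omega=\Omega_{n-2}$ let $G=(H_{n-2}-z)^{-1}$, $y=y_{n-1}$, $y'=y_n$, and
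\[
q=y^TGy,\qquad q'=y'^TGy',\qquad q''=y'^T(H_{n-1}-z)^{-1}y'=q'-\frac{(y^TGy')^2}{1+q}.
\]

Take the expectation of the first equality of \eqref{ident} for $H_n$ on $\Omega_n$, use exchangeability, and replace $\Omega_n$ by $\Omega$. The resolvents involved have norm at most $1/\delta$. By interlacing and the last claim of Lemma~\ref{ymom}, the normalized trace may be replaced by $q''$ at a cost $O(1/(N\delta))$. This gives
\[
\E\,1_\Omega\Bigl(1+zq''-\frac{dq''}{1+q''}\Bigr)=O(N^{-1/2}/\delta)=O(\delta).
\]
Since $q''\geq0$, it follows that $\E1_\Omega q''\le C$. Then \eqref{alg} gives $\E1_\Omega(q''-\mu)^2/(1+q'')\le C\delta$. Using $H_{n-1}$ in place of $H_n$, we get the same bounds for $q$, and hence for $q'$. In particular, for a small fixed $\eps>0$, the event
\[
\mathcal B=\Omega_{n-1}\cap\{|q''-\mu|>\eps\}
\]
has probability $O(\delta)$.

For $j<n$, let $\mathcal A_j$ be the event that columns $j$ and $n$ are peaked at the same row. Condition on $\mathcal A_{n-1}$, which is independent of $G$. Each of $y,y'$ then has the law of a column conditioned on an event of probability $M\varpi\gg\delta$. So with probability $1-o(1)$, $\Omega$ holds and $q,q'$ are within $\eps$ of $\mu$.

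The vector $v=y-sy'$ is exchangeable, and $\E1_\Omega\tr G\le CM$. Hence $\E1_\Omega v^TGv\le C/L^2+o(1)$. For large $L$ we thus have $v^TGv\le\mu/2$ with probability at least $3/4$. On these events $|y^TGy'|\ge\mu/2$, and so $q''<\mu-\eps$ if $\eps$ is small. Therefore $\P(\mathcal B\mid\mathcal A_{n-1})\ge1/2$.

The event $\mathcal B$ is symmetric in the first $n-1$ columns, so Bonferroni's inequality gives
\[
\P(\mathcal B)\ge\tfrac12(n-1)M\varpi^2-n^2M\varpi^3\ge c(N\varpi)^2\ge cN^{-1/50}.
\]
This contradicts $\P(\mathcal B)=O(N^{-1/20})$ and completes the proof of Lemma~\ref{heavy}. \qed

\end{document}
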